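\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\BR}{{\mathbb R}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\dr}{\,\frac{dr}{r}}
\newcommand{\dyw}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On dimension-free weak type $(1,1)$ bounds and structure of
truncated Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the maximal truncation of the vector Riesz transform on $\BR^n$
is of weak type $(1,1)$ with a constant independent of $n$. The same holds for
the $q$-variation, $q>2$, and for the jump function of the truncated
transforms. The proof rests on a local time estimate for averages over balls.
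\end{abstract}

\section{Introduction}

Throughout, $n\ge2$ and $\mu$ is a bounded signed Borel measure on $\BR^n$ with
total variation $\|\mu\|$. Its truncated vector Riesz transforms and its
maximal Riesz transform are
\[
R_r\mu(x)=c_n\int_{|y-x|>r}\frac{y-x}{|y-x|^{n+1}}\,\mu(dy),\qquad
R_*\mu(x)=\sup_{r>0}|R_r\mu(x)|,
\]
where $c_n=\Gamma(\frac{n+1}2)\pi^{-(n+1)/2}$ and $|\cdot|$ is the Euclidean
norm. On $L^2$, $R_r$ converges strongly to $R=\nabla(-\Delta)^{-1/2}$ as
$r\to0$. Calder\'on--Zygmund theory shows that $R_*$ is of weak type $(1,1)$,
with a constant that grows with $n$. Our aim is to remove the dependence on $n$.

Let $V_q$ denote the $q$-variation and $N_\delta$ the number of jumps larger
than $\delta$ (see Section \ref{sec2.1}). We prove that there are an absolute
constant $C$, and constants $C_q$ depending only on $q$, such that for all
$n$, $\mu$ and $\lambda>0$,
\begin{enumerate}
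\item[(i)] $\lambda\,|\{R_*\mu>\lambda\}|\le C\|\mu\|$,
\item[(ii)] $\lambda\,|\{V_q(R_\cdot\mu)>\lambda\}|\le C_q\|\mu\|$ for $q>2$,
\item[(iii)] $\lambda\,|\{\delta N_\delta(R_\cdot\mu)^{1/2}>\lambda\}|
\le C\|\mu\|$ for $\delta>0$.
\end{enumerate}

Stein \cite{St83} showed that the $L^p$ norm of $R$, $1<p<\infty$, is bounded
independently of $n$, and in \cite{St86} he asked about the weak type $(1,1)$.
Janakiraman \cite{Ja} obtained the bound $C\log n$ for a single component of
$R$. Recently Ouyang, Spector and Stockdale \cite{OSS} answered Stein's
question. They write $f=g+(-\Delta)^{1/2}w$, where $g$ is bounded and $w$
vanishes off a small set, and they use that $R(-\Delta)^{1/2}=\nabla$ is local.
This locality is lost when $R$ is replaced by $R_r$. Guti\'errez and Manfredi
\cite[Section 5.7]{GM} point out that (i) is therefore a separate question,
which \cite{OSS} does not settle.

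For $p>1$, dimension-free bounds for $R_*$ are due to Kucharski and Wr\'obel
\cite{KW} ($p=2$), Liu, Melentijevi\'c and Zhu \cite{LMZ} ($p\ge2$), and
Kucharski, Wr\'obel and Zienkiewicz \cite{KWZ} ($1<p<\infty$). These papers
estimate $R_*f$ in terms of $Rf$, following Mateu and Verdera \cite{MV}, who
also showed that for a single component such an estimate fails at the weak
$L^1$ endpoint. Cao, Liu, Si and Yan \cite{CLSY} proved a dimension-free weak
$L\log L$ bound for a related maximal operator with logarithmic kernel, which
is not of weak type $(1,1)$. With constants depending on $n$, inequalities of
the form (ii) and (iii) go back to \cite{CJRW,JSW}.

The usual way of passing from a sharp truncation to a smooth one is to dominate
the difference by a positive maximal operator. This cannot give (i), whatever
is known about that operator, because the modulus of the kernel of $R_r-R_{2r}$
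has integral of order $\sqrt n$. Cancellation has to be used inside each dyadic
range of radii.

We find it by means of an idea from Klimsiak's paper \cite{K} on renormalized
solutions of $-Au=\mu$, where $A$ generates a symmetric Markov process. There
the Tanaka--Meyer formula shows that a truncation of $u$ at level $\ell$ solves
an equation with an additional positive measure, of mass bounded uniformly in
$\ell$. The occupation time formula shows that the local parts of these
measures integrate in $\ell$ to the energy measure of $u$. For $A=\Delta$ and
$\psi\ge0$ the outcome is
\begin{equation}\label{eq1.1}
\int\psi(u)|\nabla u|^2\,dx\le C\|\mu\|\int\psi(\ell)\,d\ell,
\end{equation}
an estimate whose analytic form goes back to Boccardo and Gallou\"et \cite{BG}.
We apply this scheme to the average $u(r,x)$ of $f\ge0$ over the ball $B(x,r)$.
Together with the first moment $j(r,x)$ of $f$ on this ball, it solves the
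Darboux system
\[
\partial_ru=\dyw j,\qquad \partial_rj+\frac{n+1}r\,j=\nabla u .
\]
The system is hyperbolic, so the results of \cite{K} do not apply to it.
Nevertheless, after a correction that is quadratic in $j$, suitable smooth
truncations of $u$ again produce a positive measure of controlled mass. This
gives (\ref{eq1.1}) with $\sqrt n\,j$ in place of $\nabla u$, and $\sqrt n$ is
exactly the factor that is needed.

We combine this estimate with the decomposition of \cite{OSS} and obtain a
structure theorem, from which (i)--(iii) follow. It says that off a set of
measure $C\|f\|_1/\lambda$, the curve $r\mapsto R_rf(x)$ is the conjugate
Poisson integral of a function bounded by $\lambda$, plus a remainder whose
supremum and $2$-variation are at most $\lambda$.

Some further tools are borrowed. We estimate translations in $\log r$ by the
method of Alt and Luckhaus \cite{AL}. Spector and Stockdale \cite{SS} used a
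related regularity of the heat flow in logarithmic time, outside the positivity
set of an obstacle problem, to prove the weak type bound $C\sqrt n\log(1+n)$
for the Hardy--Littlewood operator. The splitting into long and short
variations and the treatment of small boxes in Section \ref{sec5} follow
\cite{CJRW}, and the shape of the boxes is that of \cite{Ja}.

\section{Notation and preliminary results}

The letter $C$ denotes absolute constants, which may change from line to line.
We write $\|F\|_{1,\infty}=\sup_{t>0}t|\{|F|>t\}|$, $D=r\partial_r$ and
$I_k=[2^k,2^{k+1}]$, $k\in\mathbb Z$. The operators $\nabla$ and $\dyw$ act in
$x$. Unless indicated otherwise, integrals in $r$ are over $(0,\infty)$ and
integrals in $x$ are over $\BR^n$.

\subsection{Variation and jumps}\label{sec2.1}

For an interval $I\subset(0,\infty)$ and $F:I\to\BR^n$ put
\[
V_q(F;I)=\sup_{r_0<\dots<r_N}\Big(\sum_i|F(r_i)-F(r_{i-1})|^q\Big)^{1/q},\qquad
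[F]_I=\sup_I|F|+V_2(F;I),
\]
where $r_i\in I$. We omit $I$ if $I=(0,\infty)$. Let $N_\delta(F)$ be the
supremum of those $N$ for which there are $s_1<t_1\le s_2<\dots\le s_N<t_N$
with $|F(t_i)-F(s_i)|>\delta$ for all $i$. These functionals are lower
semicontinuous under pointwise convergence, and for $q\ge2$,
\begin{equation}\label{eq2.1}
V_q\le V_2,\qquad \delta N_\delta^{1/2}\le V_2,\qquad
N_{2\delta}(F_1+F_2)\le N_\delta(F_1)+N_\delta(F_2).
\end{equation}

\begin{lemma}\label{lm2.1}
\begin{enumerate}
\item[\rm(i)] $[F]^2\le C\sum_k\big(\inf_{I_k}|F|^2+V_2(F;I_k)^2\big)$.
\item[\rm(ii)] If $F$ is absolutely continuous on $I_k$, then
$[F]_{I_k}^2\le C\int_{I_k}|F|(|F|+|DF|)\dr$.
\item[\rm(iii)] For measurable functions $F_k\ge0$ on $\BR^n$,
$\|(\sum_kF_k^2)^{1/2}\|_{1,\infty}\le3\sum_k\|F_k\|_{1,\infty}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The increments with both ends in one interval $[2^k,2^{k+1})$ contribute at
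most $\sum_kV_2(F;I_k)^2$ to $V_2(F)^2$. Each such interval contains at most
one left end and one right end of the other increments. So these contribute at
most $4\sum_k\sup_{I_k}|F|^2$. Finally,
$\sup_{I_k}|F|\le\inf_{I_k}|F|+V_2(F;I_k)$.

(ii) We have $|\xi-\eta|^2\le2\big||\xi|\xi-|\eta|\eta\big|$ for
$\xi,\eta\in\BR^n$, and $|D(|F|F)|\le2|F||DF|$. Hence
$V_2(F;I_k)^2\le4\int_{I_k}|F||DF|\dr$. Also
$\inf_{I_k}|F|^2\le C\int_{I_k}|F|^2\dr$.

(iii) For $t>0$,
\[
\Big|\Big\{\sum_kF_k^2>t^2\Big\}\Big|
\le\sum_k|\{F_k>t\}|+t^{-2}\sum_k\int_{\{F_k\le t\}}F_k^2\,dx
\le\frac3t\sum_k\|F_k\|_{1,\infty}.\qedhere
\]
\end{proof}

\subsection{Means over spheres and balls}

Let $B$ be the unit ball and $d\omega$ the uniform probability measure on
$\partial B$. For $h\in L^1$ put
\begin{align*}
S_rh(x)&=\int h(x+r\omega)\,d\omega,&
Y_rh(x)&=\int\omega\,h(x+r\omega)\,d\omega,\\
A_rh(x)&=\frac1{|B|}\int_Bh(x+rz)\,dz,&
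J_rh(x)&=\frac1{|B|}\int_Bz\,h(x+rz)\,dz .
\end{align*}
These operators are contractions in every $L^p$. In polar coordinates,
\begin{equation}\label{eq2.2}
A_rh=n\int_0^1t^{n-1}S_{rt}h\,dt,\qquad J_rh=n\int_0^1t^nY_{rt}h\,dt .
\end{equation}
Thus $A_rh(x)$ and $J_rh(x)$ are locally absolutely continuous in $r>0$, and
\begin{equation}\label{eq2.3}
DA_rh=n(S_rh-A_rh),\qquad DJ_rh=nY_rh-(n+1)J_rh .
\end{equation}
For $h\in C_c^\infty$, differentiation under the integral sign and the
divergence theorem give
\begin{equation}\label{eq2.4}
DA_rh=r\dyw J_rh,\qquad DS_rh=r\dyw Y_rh,\qquad r\nabla A_rh=nY_rh .
\end{equation}

\begin{lemma}\label{lm2.2}
If $h\in L^1\cap L^2$, then
$n\iint(|Y_rh|^2+|J_rh|^2)\dr\,dx\le2\|h\|_2^2$.
\end{lemma}
\begin{proof}
By density and Fatou's lemma we may take $h\in C_c^\infty$. Applying $D$ to the
last identity in (\ref{eq2.4}) and using (\ref{eq2.3}) we get
$DY_rh+(n-1)Y_rh=r\nabla S_rh$. Hence
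\[
\tfrac12D\big(\|S_rh\|_2^2+\|Y_rh\|_2^2\big)=-(n-1)\|Y_rh\|_2^2 .
\]
As $S_0h=h$, $Y_0h=0$ and $n\le2(n-1)$, this gives
$n\int\|Y_rh\|_2^2\dr\le\|h\|_2^2$. The same bound for $J_rh$ follows from
(\ref{eq2.2}) and Minkowski's inequality.
\end{proof}

\subsection{The Poisson semigroup}

Let $P_\tau=e^{-\tau(-\Delta)^{1/2}}$ and $Q_\tau=P_\tau R$. Then $P_\tau h(x)$
and $Q_\tau h(x)$ are the integrals of $h(x+y)$ against
$c_n\tau(\tau^2+|y|^2)^{-(n+1)/2}$ and $c_ny(\tau^2+|y|^2)^{-(n+1)/2}$. Put
\[
\gamma=nc_n|B|=\frac{2\,\Gamma(\frac{n+1}2)}{\sqrt\pi\,\Gamma(\frac n2)} .
\]
By log-convexity of $\Gamma$, $\sqrt n/2\le\gamma\le\sqrt n$. For
$h\in C_c^\infty$ we have the absolutely convergent integrals
\begin{align}
R_rh&=\gamma\int_r^\infty Y_\rho h\,\frac{d\rho}\rho,\qquad
Q_\tau h=\gamma\int_0^\infty\Big(1+\frac{\tau^2}{\rho^2}\Big)^{-\frac{n+1}2}
Y_\rho h\,\frac{d\rho}\rho,\label{eq2.5}\\
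P_\tau h&=\gamma\int_0^\infty\frac\tau\rho
\Big(1+\frac{\tau^2}{\rho^2}\Big)^{-\frac{n+1}2}S_\rho h\,\frac{d\rho}\rho .
\label{eq2.6}
\end{align}

We use two known results. The first is that for $F\in L^2(\BR^n;\BR^n)$,
$\delta>0$ and $q>2$,
\begin{equation}\label{eq2.7}
\big\|\sup_\tau|P_\tau F|\big\|_2+\|\delta N_\delta(P_\cdot F)^{1/2}\|_2
\le C\|F\|_2,\qquad \|V_q(P_\cdot F)\|_2\le C_q\|F\|_2 .
\end{equation}
These bounds hold for symmetric Markov semigroups and $\ell^2$-valued
functions. The scalar maximal and variational inequalities are in \cite{St70}
and \cite{JR,LX}, and they pass to $\ell^2$ by Minkowski's inequality. The
vector-valued jump inequality is proved in \cite{MSZ} for the sequences
$(T^*)^iT^iF$, $T$ doubly stochastic. One takes $T=P_\varepsilon$ and lets
$\varepsilon\to0$. The constants do not depend on $n$, since the Poisson
semigroups form a single semigroup on the disjoint union of the spaces $\BR^n$.

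The second result is the case $\alpha=\lambda=1$ of \cite[Theorem 1.2]{OSS}.

\begin{theorem}[\cite{OSS}]\label{th2.3}
Let $0\le f\in L^1\cap L^2$. There are nonnegative $g\in L^1\cap L^\infty$ and
$w\in H^1\cap L^1$ such that
\[
f=g+(-\Delta)^{1/2}w,\qquad g\le1,\qquad\|g\|_1=\|f\|_1,\qquad
|\{w>0\}|\le\|f\|_1 .
\]
\end{theorem}

\subsection{Standing assumptions}

From now on $f$ is a nonnegative function in $C_c^\infty(\BR^n)$,
$\mm=\|f\|_1$, and $g,w$ are given by Theorem \ref{th2.3}. We abbreviate
\[
u=A_rf,\qquad j=J_rf,\qquad S=S_rf .
\]
Note that $|j|\le u$, $|Y_rf|\le S$, and $r^nu$ is nondecreasing in $r$. Since
$\partial_\tau P_\tau w=P_\tau(g-f)$, for a.e. $x$ with $w(x)=0$ we have
\begin{equation}\label{eq2.8}
\frac1\tau P_\tau w(x)+\frac1\tau\int_0^\tau P_tf(x)\,dt
=\frac1\tau\int_0^\tau P_tg(x)\,dt\le1\quad\mbox{for all }\tau>0 .
\end{equation}
We denote the set of these $x$ by $E$. Thus $|\BR^n\setminus E|\le\mm$.

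\section{Energy of truncations}

The following estimate is the counterpart of (\ref{eq1.1}) for averages over
balls.

\begin{proposition}\label{prop3.1}
For every $\ell>0$,
\begin{equation}\label{eq3.1}
n\iint\frac{|j|^2}{(\ell+u)^{3/2}}\Big(1+\frac S{\ell+u}\Big)\dr\,dx
\le\frac{8\mm}{\sqrt\ell}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\psi(s)=(\ell+s)^{-3/2}$ and $\Phi(s)=\int_0^\infty(s-t)^+\psi(t)\,dt$,
$s\ge0$. Then $\Phi''=\psi$ and $0\le\Phi(s)\le2s/\sqrt\ell$. Put
\[
H=\Phi(u)+\tfrac12\psi(u)|j|^2 .
\]
By (\ref{eq2.3}) and (\ref{eq2.4}), $Du=r\dyw j=n(S-u)$ and
$Dj=r\nabla u-(n+1)j$. Therefore
\begin{align*}
DH&=r\Phi'(u)\dyw j+\psi(u)\,j\cdot\big(r\nabla u-(n+1)j\big)
+\tfrac n2\psi'(u)(S-u)|j|^2\\
&=r\dyw\big(\Phi'(u)j\big)
-\psi(u)|j|^2\Big(n+1+\frac{3n}4\,\frac{S-u}{\ell+u}\Big).
\end{align*}
The last bracket is at least $\frac n4(1+\frac S{\ell+u})$. For bounded $r$, the
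functions $u$ and $j$ are smooth and compactly supported in $x$, so the
divergence integrates to zero. We integrate the identity with respect to
$dx\,dr/r$. Since $H\ge0$, and $H=\Phi(f)\le2f/\sqrt\ell$ at $r=0$, we get
(\ref{eq3.1}).
\end{proof}

To control a gradient as well, we average $u$ over a range of $\log r$ of
length about $1/n$. With $a=8n$, put
\[
U(r)=a\int_0^\infty e^{-a\sigma}u(re^\sigma)\,d\sigma,\qquad
G(r)=a\int_0^\infty e^{-(a-1)\sigma}j(re^\sigma)\,d\sigma .
\]

\begin{corollary}\label{cor3.2}
We have $u\le2U$ and $DU=r\dyw G$. For every $\ell>0$,
\begin{equation}\label{eq3.2}
\iint_{\{U\le\ell\}}\Big(n|G|^2+\frac{r^2}n|\nabla U|^2\Big)\dr\,dx
\le C\ell\,\mm .
\end{equation}
\end{corollary}
\begin{proof}
The equation follows from (\ref{eq2.4}). Since
$u(re^\sigma)\ge e^{-n\sigma}u(r)$, we have $U\ge\frac89u$. Moreover,
$r^{-a}U(r)=a\int_r^\infty\rho^{-a-1}u(\rho)\,d\rho$ is nonincreasing. Hence
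\begin{equation}\label{eq3.3}
\ell+u(re^\sigma)\le2e^{a\sigma}(\ell+U(r)),\qquad\sigma\ge0 .
\end{equation}
Using $r\nabla u=Dj+(n+1)j$ and integrating by parts in $\sigma$ we obtain
\[
r\nabla U(r)=-aj(r)+a(a+n+2)\int_0^\infty e^{-(a+1)\sigma}j(re^\sigma)\,d\sigma .
\]
Let $\zeta=|j|(\ell+u)^{-3/4}$. By (\ref{eq3.3}),
$(\ell+U(r))^{-3/4}|j(re^\sigma)|\le2e^{6n\sigma}\zeta(re^\sigma)$. As
$a-1-6n\ge n$, it follows that
\[
(\ell+U)^{-3/4}\Big(|G|+\frac rn|\nabla U|\Big)
\le C\zeta(r)+Cn\int_0^\infty e^{-n\sigma}\zeta(re^\sigma)\,d\sigma .
\]
By Minkowski's inequality and (\ref{eq3.1}), the squared norm of the right-hand
side in $L^2(dx\,dr/r)$ is at most $C\mm/(n\sqrt\ell)$. This yields
(\ref{eq3.2}).
\end{proof}

The next estimate replaces the fact that $\nabla w=0$ a.e. on $E$. It is again
of the form (\ref{eq1.1}). This time we truncate the harmonic function
$P_\tau w$ at multiples of the harmonic function $\tau$.

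\begin{proposition}\label{prop3.3}
$\displaystyle\int_E\int_0^\infty|\nabla P_\tau w|^2\,\frac{d\tau}\tau\,dx
\le8\mm$.
\end{proposition}
\begin{proof}
Let $h=P_\tau w/\tau\ge0$ and $\phi(s)=s/(1+s)$. Since $\tau h$ is harmonic in
$(\tau,x)$,
\[
(\partial_\tau^2+\Delta)\big(\tau\phi(h)\big)
=\tau\phi''(h)\big(|\nabla h|^2+|\partial_\tau h|^2\big).
\]
Put $L(\tau)=\int\tau\phi(h)\,dx$. Locally uniformly in $\tau>0$, each
derivative of $P_\tau w$ is bounded by a multiple of
$P_1w\in L^1\cap L^\infty$. So we may differentiate under the integral sign,
and $\int\Delta\phi(h)\,dx=0$. We have $\phi''<0$, and $\phi''(h)\le-1/4$ on
$E$ because $h\le1$ there by (\ref{eq2.8}). Thus
\begin{equation}\label{eq3.4}
-L''(\tau)\ge\frac1{4\tau}\int_E|\nabla P_\tau w|^2\,dx .
\end{equation}
In particular, $L$ is concave and nonnegative on $(0,\infty)$. By this and
(\ref{eq2.8}),
\[
0\le L'(\tau)\le\frac{L(\tau)}\tau\le|\BR^n\setminus E|+\int_Eh\,dx
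\le\mm+\|g\|_1=2\mm .
\]
It remains to integrate (\ref{eq3.4}) in $\tau$.
\end{proof}

\section{Occupation of high levels}

To remove the weight from (\ref{eq3.1}) we need to know that $u(r,x)$ is large
only for few $r$.

\begin{lemma}\label{lm4.1}
Let $K=8e^2$. For all $x\in E$ and $r>0$,
$\int_r^{er}U(\rho,x)\,\frac{d\rho}\rho\le K$.
\end{lemma}
\begin{proof}
Let $\tau=r/\sqrt n$. If $t\in[\tau/2,\tau]$ and $\rho\in[r,er]$, then
$\gamma t/\rho\ge1/(4e)$ and $(1+t^2/\rho^2)^{-(n+1)/2}\ge1/e$. So
(\ref{eq2.6}) and (\ref{eq2.8}) give the assertion with $S$ in place of $U$. By
(\ref{eq2.2}) and the definition of $U$, the function $U(\cdot,x)$ is an
average of dilates of $S(\cdot,x)$ with respect to a probability measure.
\end{proof}

\begin{proposition}\label{prop4.2}
For every $\ell\ge8K$,
\begin{equation}\label{eq4.1}
\int_E\int\mathbf 1_{\{u\ge\ell\}}\dr\,dx\le\frac{C\mm}{\ell^2}.
\end{equation}
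\end{proposition}
\begin{proof}
Since $u\le2U$, it suffices to prove (\ref{eq4.1}) for $U$ and $\ell\ge4K$. Fix
a smooth $\varphi:\BR\to[0,1]$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on
$[1,\infty)$. We pass to the variable $s=\log r$ and put $z=\varphi(U/\ell)$.
The function $z$ has compact support in $x$, because $u\to0$ as $|x|\to\infty$,
uniformly in $r$. By Corollary \ref{cor3.2}, it solves the truncated equation
\begin{equation}\label{eq4.2}
\partial_sz=e^s\dyw X-\nu,
\end{equation}
where $X=\ell^{-1}\varphi'(U/\ell)G$ and
$\nu=e^s\ell^{-2}\varphi''(U/\ell)\nabla U\cdot G$. Put
\[
\alpha(s)=\sqrt n\,\|X(s)\|_2,\qquad
\beta(s)=\frac{e^s}{\sqrt n}\|\nabla z(s)\|_2,\qquad\kappa(s)=\|\nu(s)\|_1 .
\]
By (\ref{eq3.2}), $\int_\BR(\alpha^2+\beta^2+\kappa)\,ds\le C\mm/\ell$.

Let $0<t\le1$. We integrate (\ref{eq4.2}) over $[s,s+t]$ and test the result
with $z(s+t)-z(s)$, whose modulus is at most $1$. This gives
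\[
\|z(s+t)-z(s)\|_2^2\le\int_0^t\Big(e\,\alpha(s+\sigma)
\big(\beta(s)+\beta(s+t)\big)+\kappa(s+\sigma)\Big)\,d\sigma .
\]
By the Cauchy--Schwarz inequality in $s$,
\begin{equation}\label{eq4.3}
\int_\BR\|z(s+t)-z(s)\|_2^2\,ds\le\frac{Ct\,\mm}\ell .
\end{equation}

Let $t_0=4K/\ell\le1$. Suppose that $x\in E$ and $U(e^s,x)\ge\ell$, so that
$z(s,x)=1$. By Lemma \ref{lm4.1}, the set of $t\in[0,1]$ with
$U(e^{s+t},x)>\ell/2$ has measure at most $t_0/2$. For the other $t\in[0,1]$ we
have $z(s+t,x)=0$. Therefore
\[
\mathbf 1_{\{U(e^s,x)\ge\ell\}}\le\frac2{t_0}\int_0^{t_0}|z(s+t,x)-z(s,x)|^2\,dt,
\qquad x\in E,\ s\in\BR .
\]
By (\ref{eq4.3}), the integral of the right-hand side in $(s,x)$ is at most
$Ct_0\mm/\ell\le C\mm/\ell^2$.
\end{proof}

\begin{corollary}\label{cor4.3}
There is a set $E'$ with $|\BR^n\setminus E'|\le C\mm$ such that for all
$x\in E'$ and $k\in\mathbb Z$,
\begin{gather}
n\int\frac{|j|^2}{(1+u)^{3/2}}\Big(1+\frac S{1+u}\Big)\dr\le1,\label{eq4.4}\\
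\sup_{r>0}u\le C\sqrt n,\qquad\int_{I_k}(1+u)^{3/2}\dr\le C,\qquad
\int_{I_k}(1+u)^{7/2}\dr\le Cn^{3/4}.\label{eq4.5}
\end{gather}
\end{corollary}
\begin{proof}
By (\ref{eq3.1}) with $\ell=1$, (\ref{eq4.4}) fails on a set of measure at most
$8\mm$. Let $\ell_0=8K$. If $u(r,x)>e\ell_0\sqrt n$ for some $r$, then
$u(\cdot,x)\ge\ell_0\sqrt n$ on $[r,re^{1/n}]$. By (\ref{eq4.1}), the set of
such $x\in E$ has measure at most $n\cdot C\mm/n=C\mm$. Summing (\ref{eq4.1})
over the levels $2^i\ell_0$, $i\ge0$, we also get
\[
\int_E\int\Big(u^{3/2}\mathbf 1_{\{u\ge\ell_0\}}
+n^{-3/4}u^{7/2}\mathbf 1_{\{\ell_0\le u\le e\ell_0\sqrt n\}}\Big)\dr\,dx
\le C\mm .
\]
So the inner integral exceeds $1$ on a subset of $E$ of measure at most $C\mm$.
Removing these three sets from $E$ we obtain $E'$.
\end{proof}

\section{Short variations}\label{sec5}

We integrate the second identity in (\ref{eq2.3}) and use (\ref{eq2.5}). Since
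$j\to0$ as $r\to\infty$, we get
\begin{equation}\label{eq5.1}
R_rf=\frac{(n+1)\gamma}n\int_r^\infty j(\rho)\,\frac{d\rho}\rho
-\frac\gamma n\,j(r).
\end{equation}
We first study the last term, whose coefficient is at most $n^{-1/2}$. For
$h\in L^1$ put
\[
\VV_kh(x)=[J_\cdot h(x)]_{I_k},\qquad\VV h=\Big(\sum_k(\VV_kh)^2\Big)^{1/2}.
\]
If $h_i\to h$ in $L^1$, then $J_rh_i(x)\to J_rh(x)$ for all $r,x$. Hence
$\VV_kh\le\liminf_i\VV_kh_i$, and $\VV_k$ is countably subadditive on $L^1$. By
Lemma \ref{lm2.1}(ii) and (\ref{eq2.3}),
\begin{equation}\label{eq5.2}
(\VV_kh)^2\le Cn\int_{I_k}|J_rh|\big(|J_rh|+|Y_rh|\big)\dr .
\end{equation}

\begin{lemma}\label{lm5.1}
For all $h\in L^1$ and $k\in\mathbb Z$,
$\|\VV_kh\|_{1,\infty}\le Cn^{7/16}\|h\|_1$.
\end{lemma}
\begin{proof}
Let $x\in E'$. By (\ref{eq5.2}) and the Cauchy--Schwarz inequality,
\[
(\VV_kf)^2\le Cn\Big(\int_{I_k}\frac{|j|^2(u+S)}{(1+u)^{5/2}}\dr\Big)^{1/2}
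\Big(\int_{I_k}(u+S)(1+u)^{5/2}\dr\Big)^{1/2}.
\]
By (\ref{eq4.4}), the first integral is at most $1/n$. Since $S=u+Du/n$, the
second one is at most
\[
2\int_{I_k}(1+u)^{7/2}\dr+\frac1n\sup_r(1+u)^{7/2}\le Cn^{3/4},
\]
by (\ref{eq4.5}). Thus $(\VV_kf)^2\le Cn^{7/8}$ on $E'$, and so
$|\{\VV_kf>Cn^{7/16}\}|\le C\|f\|_1$. Applying this to all positive multiples of
$f$ proves the lemma for $0\le h\in C_c^\infty$. In general we approximate $h^+$
and $h^-$ in $L^1$ and use Fatou's lemma.
\end{proof}

The exponent $7/16$ is smaller than $1/2$. The difference pays for the
summation over $k$.

\begin{proposition}\label{prop5.2}
$|\{\VV f>3\sqrt n\}|\le C\mm$.
\end{proposition}
\begin{proof}
Between consecutive generations of dyadic cubes we insert the partitions
obtained by bisecting one coordinate at a time. Each resulting box $Q$ has half
the volume of its parent. If its longest side is $2^{s(Q)}$, then its shortest
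side is at least $2^{s(Q)-1}$. Consider the maximal boxes $Q$ on which the mean
$f_Q$ of $f$ exceeds $1$. They are disjoint, $f_Q\le2$ and $\sum|Q|\le\mm$. Put
\[
b_Q=(f-f_Q)\mathbf 1_Q,\qquad b_s=\sum_{s(Q)=s}b_Q,\qquad f_0=f-\sum_sb_s .
\]
Then $\|f_0\|_2^2\le2\mm$, $\int b_Q\,dx=0$, $\|b_Q\|_1\le4|Q|$ and
$\sum_s\|b_s\|_1\le2\mm$. Let $\Omega$ be the union of the concentric dilates
$(1+1/n)Q$, so that $|\Omega|\le e\mm$. Let $N$ be the least integer with
$2^N\ge8n^3$.

A point $x\notin\Omega$ is at distance at least $2^{s(Q)}/(4n)$ from $Q$. Hence
$\VV_kb_s(x)=0$ if $s\ge k+N$. Outside $\Omega$ we therefore have
$\VV f\le\VV f_0+F_1+F_2$, where
\[
F_1=\Big(\sum_k\Big(\VV_k\sum_{|s-k|<N}b_s\Big)^2\Big)^{1/2},\qquad
F_2=\sum_{i\ge N}\Big(\sum_k(\VV_kb_{k-i})^2\Big)^{1/2}.
\]
By (\ref{eq5.2}) and Lemma \ref{lm2.2}, $\|\VV f_0\|_2^2\le C\mm$. By Lemma
\ref{lm2.1}(iii) and Lemma \ref{lm5.1},
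\[
\|F_1\|_{1,\infty}\le CNn^{7/16}\mm\le C\sqrt n\,\mm .
\]

To estimate $F_2$, let $i\ge N$, $r\in I_k$ and
$\varepsilon=\sqrt n\,2^{-i}\le1/n$. The boxes with $s(Q)=k-i$ have diameter at
most $\varepsilon r$. Since $\int b_Q\,dx=0$, those contained in $B(x,r)$
together contribute at most $4\varepsilon$ to $|J_rb_{k-i}(x)|$. The other
boxes meeting $B(x,r)$ lie in a shell of volume
\[
\big((1+\varepsilon)^n-(1-\varepsilon)^n\big)|B(x,r)|\le Cn\varepsilon|B(x,r)| .
\]
Thus $|J_rb_{k-i}|\le Cn^{3/2}2^{-i}$ everywhere. As $J_r$ and $Y_r$ are
contractions in $L^1$, (\ref{eq5.2}) gives
\[
\|\VV_kb_{k-i}\|_2^2\le Cn^{5/2}2^{-i}\|b_{k-i}\|_1 .
\]
Consequently,
$\|F_2\|_2\le C\sum_{i\ge N}(n^{5/2}2^{-i}\mm)^{1/2}\le C\mm^{1/2}$. So each of
$\VV f_0$, $F_1$, $F_2$ exceeds $\sqrt n$ only on a set of measure at most
$C\mm$.
\end{proof}

\begin{theorem}\label{th5.3}
Let $v_k(x)=V_2(R_\cdot f(x);I_k)$ and $v=(\sum_kv_k^2)^{1/2}$. Then
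$\|v\|_{1,\infty}\le C\mm$.
\end{theorem}
\begin{proof}
By (\ref{eq5.1}),
\[
v_k\le2\sqrt n\int_{I_k}|j|\dr+n^{-1/2}\VV_kf .
\]
On $E'$, the Cauchy--Schwarz inequality, (\ref{eq4.5}) and (\ref{eq4.4}) give
\[
\sum_kn\Big(\int_{I_k}|j|\dr\Big)^2\le Cn\int\frac{|j|^2}{(1+u)^{3/2}}\dr\le C .
\]
By this and Proposition \ref{prop5.2}, $|\{v>C\}|\le C\|f\|_1$. We conclude by
applying this bound to all positive multiples of $f$.
\end{proof}

\section{Structure of truncated Riesz transforms}

\begin{theorem}\label{th6.1}
Define $Z_r$ by
\[
R_rf=Q_{r/\sqrt n}\,g+Z_r,\qquad r>0 .
\]
Then $|\{x:\sup_r|Z_r(x)|+V_2(Z_\cdot(x))>1\}|\le C\|f\|_1$.
\end{theorem}
\begin{proof}
The function $\Theta(t)=(1+\frac1{nt^2})^{-(n+1)/2}$ increases from $0$ to $1$
on $(0,\infty)$. By Bernoulli's inequality, $\Theta(t)\le2t^2$ and
$1-\Theta(t)\le t^{-2}$. By (\ref{eq2.5}) and Fubini's theorem,
\[
Q_{r/\sqrt n}f=\int_0^\infty R_{rt}f\,d\Theta(t).
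\]
Let $r\in I_k$. Then $|R_{rt}f-R_rf|$ is at most the sum of those $v_l$ for
which $I_l$ meets the interval with ends $r$ and $rt$. For $i\ge2$, the index
$l=k+i$ occurs only if $t\ge2^{i-1}$, and $l=k-i$ only if $t\le2^{1-i}$. Hence
\begin{equation}\label{eq6.1}
|R_rf-Q_{r/\sqrt n}f|\le C\sum_l4^{-|l-k|}v_l,\qquad r\in I_k .
\end{equation}

By Theorem \ref{th2.3}, $Rf=Rg+\nabla w$, so
$Q_\tau f=Q_\tau g+\nabla P_\tau w$. Let $I_k'=n^{-1/2}I_k$. From (\ref{eq6.1})
we get
\[
\inf_{I_k}|Z|\le C\sum_l4^{-|l-k|}v_l
+C\Big(\int_{I_k'}|\nabla P_\tau w|^2\,\frac{d\tau}\tau\Big)^{1/2}.
\]
Directly from the definition of $Z$,
\[
V_2(Z;I_k)\le v_k
+\Big(\int_{I_k'}|\tau\partial_\tau Q_\tau g|^2\,\frac{d\tau}\tau\Big)^{1/2}.
\]
Lemma \ref{lm2.1}(i) and Young's inequality on $\mathbb Z$ now give
$[Z]\le C(v+W)$, where
\[
W^2=\int_0^\infty\big(|\nabla P_\tau w|^2+|\tau\partial_\tau Q_\tau g|^2\big)
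\,\frac{d\tau}\tau .
\]
By Proposition \ref{prop3.3} and Plancherel's theorem,
$\int_EW^2\,dx\le8\mm+\frac14\|g\|_2^2\le9\mm$. The assertion follows from this,
Theorem \ref{th5.3} and the bound $|\BR^n\setminus E|\le\mm$.
\end{proof}

\begin{theorem}\label{th6.2}
There is an absolute constant $C$, and for each $q>2$ a constant $C_q$
depending only on $q$, such that for every $n\ge2$, every bounded signed Borel
measure $\mu$ on $\BR^n$ and every $\delta>0$,
\begin{gather*}
\|R_*\mu\|_{1,\infty}\le C\|\mu\|,\\
\|V_q(R_\cdot\mu)\|_{1,\infty}\le C_q\|\mu\|,\qquad
\|\delta N_\delta(R_\cdot\mu)^{1/2}\|_{1,\infty}\le C\|\mu\| .
\end{gather*}
\end{theorem}
\begin{proof}
Suppose first that $\mu=f\,dx$, and put $F=Rg$. Then
$\|F\|_2^2=\|g\|_2^2\le\mm$. By (\ref{eq2.1}),
\begin{gather*}
R_*f\le\sup_\tau|P_\tau F|+[Z],\qquad V_q(R_\cdot f)\le V_q(P_\cdot F)+[Z],\\
\delta N_\delta(R_\cdot f)^{1/2}\le\delta N_{\delta/2}(P_\cdot F)^{1/2}+2[Z].
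\end{gather*}
By Theorem \ref{th6.1}, (\ref{eq2.7}) and Chebyshev's inequality, each
left-hand side exceeds $3$ on a set of measure at most $C\mm$, or $C_q\mm$ in
the second case. Replacing $f$ by $3f/\lambda$ and $\delta$ by $3\delta/\lambda$
we get the theorem for $0\le f\in C_c^\infty$.

Now let $\mu\ge0$. Choose $0\le f_i\in C_c^\infty$ with $\|f_i\|_1\le\|\mu\|$
and $f_i\,dx\to\mu$ narrowly. For fixed $x$ we have $R_rf_i(x)\to R_r\mu(x)$
whenever $\mu(\partial B(x,r))=0$, hence for all but countably many $r$. Since
$r\mapsto R_r\mu(x)$ is right-continuous, its supremum, variation and number of
jumps can be computed using only these $r$. Lower semicontinuity and Fatou's
lemma give the estimates for $\mu$. For a signed measure we use the Jordan
decomposition and (\ref{eq2.1}).
\end{proof}

\begin{corollary}
For $1<p\le2$ and $h\in L^p(\BR^n)$, $\|R_*h\|_p\le C(p-1)^{-1}\|h\|_p$.
\end{corollary}
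\begin{proof}
The case $p=2$ is proved in \cite{KW}. For $1<p\le3/2$ we interpolate it with
Theorem \ref{th6.2} by the Marcinkiewicz theorem. For $3/2<p<2$ we then apply
the Riesz--Thorin theorem to the linearizations of $R_*$.
\end{proof}

The order $(p-1)^{-1}$ cannot be improved in any dimension, because
$|Rh|\le R_*h$ and each component of $R$ has $L^p$ norm $\tan\frac\pi{2p}$ for
$1<p\le2$ (see \cite{IM}).

\begin{thebibliography}{99}

\bibitem{AL} H. W. Alt, S. Luckhaus, Quasilinear elliptic-parabolic
differential equations, Math. Z. 183 (1983), 311--341.

\bibitem{BG} L. Boccardo, T. Gallou\"et, Non-linear elliptic and parabolic
equations involving measure data, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{CJRW} J. T. Campbell, R. L. Jones, K. Reinhold, M. Wierdl, Oscillation
and variation for singular integrals in higher dimensions, Trans. Amer. Math.
Soc. 355 (2003), 2115--2137.

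\bibitem{CLSY} M. Cao, H. Liu, Z. Si, H. Yan, Dimension-free bounds for maximal
operators associated to log kernel and applications, arXiv:2610.32641.

\bibitem{GM} C. E. Guti\'errez, J. Manfredi, A direct obstacle proof of a
dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms,
arXiv:2610.26478.

\bibitem{IM} T. Iwaniec, G. Martin, Riesz transforms and related singular
integrals, J. Reine Angew. Math. 473 (1996), 25--57.

\bibitem{Ja} P. Janakiraman, Weak-type estimates for singular integrals and the
Riesz transform, Indiana Univ. Math. J. 53 (2004), 533--555.

\bibitem{JR} R. L. Jones, K. Reinhold, Oscillation and variation inequalities
for convolution powers, Ergodic Theory Dynam. Systems 21 (2001), 1809--1829.

\bibitem{JSW} R. L. Jones, A. Seeger, J. Wright, Strong variational and jump
inequalities in harmonic analysis, Trans. Amer. Math. Soc. 360 (2008),
6711--6742.

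\bibitem{K} T. Klimsiak, On uniqueness and structure of renormalized solutions
to integro-differential equations with general measure data, arXiv preprint,
March 2020.

\bibitem{KW} M. Kucharski, B. Wr\'obel, A dimension-free estimate on $L^2$ for
the maximal Riesz transform in terms of the Riesz transform, Math. Ann. 386
(2023), 1017--1039.

\bibitem{KWZ} M. Kucharski, B. Wr\'obel, J. Zienkiewicz, Dimension-free $L^p$
estimates for higher order maximal Riesz transforms in terms of the Riesz
transforms, arXiv preprint, 2023.

\bibitem{LX} C. Le Merdy, Q. Xu, Strong $q$-variation inequalities for analytic
semigroups, Ann. Inst. Fourier 62 (2012), 2069--2097.

\bibitem{LMZ} J. Liu, P. Melentijevi\'c, J.-F. Zhu, $L^p$ norm of truncated
Riesz transform and an improved dimension-free $L^p$ estimate for maximal Riesz
transform, Math. Ann. 389 (2024).

\bibitem{MV} J. Mateu, J. Verdera, $L^p$ and weak $L^1$ estimates for the
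maximal Riesz transform and the maximal Beurling transform, Math. Res. Lett. 13
(2006), 957--966.

\bibitem{MSZ} M. Mirek, E. M. Stein, P. Zorin-Kranich, Jump inequalities via
real interpolation, Math. Ann. 376 (2020), 797--819.

\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free
weak-type $(1,1)$ bound for the vector Riesz transform on $\BR^n$,
arXiv:2608.18068.

\bibitem{SS} D. Spector, C. B. Stockdale, The weak-type $(1,1)$ bound for the
Hardy--Littlewood maximal function is $O(\sqrt n\log n)$, arXiv:2609.05377.

\bibitem{St70} E. M. Stein, Topics in Harmonic Analysis Related to the
Littlewood--Paley Theory, Princeton University Press, 1970.

\bibitem{St83} E. M. Stein, Some results in harmonic analysis in $\BR^n$, for
$n\to\infty$, Bull. Amer. Math. Soc. 9 (1983), 71--73.

\bibitem{St86} E. M. Stein, Problems in harmonic analysis related to curvature
and oscillatory integrals, Proc. Internat. Congress Math. (Berkeley, 1986),
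196--221.

\end{thebibliography}

\end{document}
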